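\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\LL}{\mathcal L}
\newcommand{\MM}{\mathcal M}
\newcommand{\NN}{\mathcal N}
\newcommand{\ev}[1]{\langle #1\rangle}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Res}{Res}

\begin{document}

\title[Roth's exponent for nonlinear differential equations]{Kolchin, Liouville, Pad\'e, and Stokes: Roth's exponent for nonlinear differential equations}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
In 1959 E.~Kolchin raised the problem of extending Roth's theorem to power series that satisfy an algebraic differential equation: is the order of contact of an irrational solution with rational functions of degree $n$ at most $(2+o(1))n$? The linear case was settled in the 1980s by the Chudnovskys and by Osgood. We show that the answer is affirmative for all divergent solutions of equations of any order, and for all solutions of equations of the first order. Convergent solutions of nonlinear equations of higher order are not covered. We use Wronskians and an estimate of Liouville--Green type, tools that also appear in the analysis of Pad\'e approximants to semiclassical functions. Variational equations, the Stokes phenomenon and subharmonic functions supply the rest.
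\end{abstract}

\maketitle

\section{Pad\'e approximants to solutions of differential equations}

A rational function of degree $n$ has $2n+1$ free parameters, and a diagonal Pad\'e approximant spends them on matching the Taylor coefficients of a given series $f$. Sometimes it matches more coefficients than it was asked to, and a block appears in the Pad\'e table. For the lacunary series $\sum z^{3^j}$ the order of contact is $3n$ infinitely often. For an irrational algebraic $f$ it is at most $(2+o(1))n$. This functional counterpart of Roth's theorem is due to Uchiyama \cite{Uch}; see \cite{AMRS} for a recent quantitative version and \cite{AY} for its place in Pad\'e theory.

Kolchin \cite{Kol} noticed that Liouville's argument applies to solutions of algebraic \emph{differential} equations. It gives a bound $Cn$, where $C$ depends on the order and the degree of the equation. The question of whether $C$ can always be replaced by $2+o(1)$ is known as \emph{Kolchin's problem}. D.~and G.~Chudnovsky \cite{CC} and Osgood \cite{Osg} solved it for linear equations. Their proofs use Wronskians of products of solutions, and depend on the space of solutions being finite-dimensional.

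Some nonlinear equations are within reach of complex analysis. If $f$ converges and has a multivalued continuation outside a compact set of capacity zero, the exponent $2$ follows from Stahl's convergence theorem \cite{Sta} (see also \cite{Kom}). But the branch points of a solution of a nonlinear equation move from sheet to sheet, and need not lie over such a set. A formal solution may also have no sum at all. As far as we know, the problem has remained open even for Abel's equation, in which $y'$ is a cubic polynomial in $y$.

A special case of the problem is the setting of the work of Nuttall \cite{Nut} and of Mart\'{\i}nez-Finkelshtein, Rakhmanov and Suetin \cite{MRS} on functions with a rational logarithmic derivative. There the Wronskian built from an approximant is essentially a polynomial, and the interpolation conditions use up all but a bounded number of its zeros. This yields Laguerre's linear equation with a large parameter, which is then treated by the Liouville--Green method.

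In this paper we treat nonlinear equations. We solve Kolchin's problem for every divergent series, whatever the order of its equation. Adding an argument from potential theory, we solve it completely for equations of the first order.

Several tools are borrowed. Wronskians of almost invariant spaces of monomials come from \cite{CC,Osg} and from Steinmetz \cite{Ste}. Higher variational equations are a familiar way of linearizing a problem in differential Galois theory \cite{MoRS}. The treatment of multivalued solutions rests on a theorem of Eremenko and Sodin \cite{ES}. The new point is that the spaces of monomials can be made almost independent of the solution, so that $f$ may be replaced by a short section of its Taylor series.

\section{Statement of the problem}\label{sec:statement}

Let $f\in\C[[z]]\setminus\C(z)$ satisfy
\begin{equation}\label{ade}
A\bigl(z,f,f',\dots,f^{(\ell)}\bigr)=0,
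\end{equation}
where $A(z,y_0,\dots,y_\ell)$ is a nonzero polynomial. We take $\ell$ as small as possible, and then $A$ of the least degree in $y_\ell$, so that $\partial A/\partial y_\ell$ does not vanish on $f$. We interpolate at the origin and write $\ord$ for the order of vanishing there. The \emph{approximation exponent} of $f$ is
$$
\varkappa(f):=\limsup_{\pi\in\C(z),\ \deg\pi\to\infty}\frac{\ord(f-\pi)}{\deg\pi}.
$$
Pad\'e approximants show that $\varkappa(f)\ge2$. The classical upper bounds are these.

\begin{theorem}[\cite{Kol,Uch,CC,Osg}]\label{thm:known}
(i) $\varkappa(f)\le\max\sum_i(i+1)e_i$, where the maximum is over the monomials $\prod y_i^{e_i}$ of $A$.

(ii) If $f$ is algebraic, or satisfies a linear differential equation over $\C(z)$, then $\varkappa(f)=2$.
\end{theorem}

We shall prove that $\varkappa(f)=2$ whenever $f$ diverges (Theorem~\ref{thm:div}) and whenever $\ell=1$ (Theorem~\ref{thm:first}). Both proofs are by contradiction. By (ii) we may suppose that $f$ is transcendental, and we have to refute the following.

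\begin{assumption}\label{ass}
There are $d>2$ and, for infinitely many $n$, an irreducible fraction $\pi=P/Q$ of degree $n$ such that $\ord(Qf-P)\ge dn$.
\end{assumption}

\begin{remark}
Suppose that $af'=bf$ with polynomials $a,b$, as in \cite{MRS,Nut}, and let $R=Qf-P$. The Wronskian of $Qf$ and $P$, multiplied by $a/f$, is
$$
a(P'Q-PQ')-bPQ=bRQ-a(R'Q-RQ').
$$
The left-hand side is a nonzero polynomial of degree at most $2n+O(1)$, and the right-hand side has order at least $dn-1$. This refutes Assumption~\ref{ass} at once, and a similar comparison of degree and order appears in Section~\ref{sec:div}.
\end{remark}

We usually omit the index $n$, and pass to subsequences without comment. The letter $C$ denotes constants independent of $n$. For a series $F$, we write $F^{[m]}$ for the sum of its terms of degree less than $m$. The Riesz measure of $u$ is $\Delta u/2\pi$.

We often use the following compactness principle \cite[\S3.2]{Hor}. A sequence of subharmonic functions in a domain, locally uniformly bounded above, has a subsequence that either tends to $-\infty$ locally uniformly, or converges in $L^1_{\rm loc}$, together with the gradients, to a subharmonic function. In the first case we say that the limit is identically $-\infty$.

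\section{Laguerre and Wronski, or linear equations attached to a nonlinear one}\label{sec:alg}

The field $\F=\C(z,f,\dots,f^{(\ell)})\subset\C((z))$ is closed under $D=d/dz$. The elements $y_i=f^{(i)}$, $0\le i<\ell$, form a transcendence basis over $\C(z)$, so the partial derivatives $\partial_i=\partial/\partial y_i$ extend to commuting derivations of $\F$. Let $D$ and the $\partial_i$ act coefficientwise on $\F[[x]]$, and put
$$
\tau(a):=\sum_{j\ge0}D^ja\,\frac{x^j}{j!}\quad(a\in\F),\qquad \nabla:=D-\partial_x .
$$
The kernel of $\nabla$ is $\tau(\F)$. For a multi-index $\alpha$ define
$$
\xi_\alpha:=\partial^\alpha\tau(f).
$$
Thus $\xi_0$ is the solution at $z+x$ in terms of its initial data at $z$, and the other $\xi_\alpha$ are its variations. Give $\xi_\alpha$ the weight $|\alpha|+1$. Let $L_s\subset\F[[x]]$ be the $\F$-span of the monomials in the $\xi_\alpha$ of weight at most $s$, and let $N_s=\dim_\F L_s$. Then
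\begin{equation}\label{incl}
\xi_\alpha L_s\subset L_{s+|\alpha|+1},\qquad \partial^\alpha L_s\subset L_{s+|\alpha|}.
\end{equation}

\begin{lemma}\label{lem:L}
(i) For every integer $T\ge1$ and every $\delta>0$ there is an $s$ with $N_{s+T}\le(1+\delta)N_s$.

(ii) $L_s$ has a basis $e_i=x^i/i!+O(x^{N_s})$, $0\le i<N_s$. There is an operator $\LL_s=D^{N_s}+\sum_{i<N_s}a_iD^i$ with $a_i\in\F$ such that $L_s$ is the kernel of $\partial_x^{N_s}+\sum\tau(a_i)\partial_x^i$.
\end{lemma}

\begin{proof}
(i) The monomials, counted by weight, have the generating function $\prod_\alpha(1-t^{|\alpha|+1})^{-1}$, which converges for $|t|<1$. So $N_s$ grows more slowly than any exponential, whereas the failure of (i) would force exponential growth.

(ii) The commutator $[\nabla,\partial_i]=[D,\partial_i]$ is a derivation of $\F$ that kills $\C(z)$. Hence it is an $\F$-linear combination of the $\partial_j$. Since $\nabla\xi_0=0$, induction shows that $\nabla\xi_\alpha$ is a combination of the $\xi_\beta$ with $|\beta|\le|\alpha|$. Therefore $\nabla L_s\subset L_s$.

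The nonzero elements of $L_s$ have exactly $N_s$ different orders in $x$, and $\nabla$ lowers a positive order by one. So these orders are $0,\dots,N_s-1$, which gives the basis. Its Wronskian is a unit of $\F[[x]]$, so $L_s$ is the kernel of an operator $\partial_x^{N_s}+\sum_{i<N_s} b_i\partial_x^i$ with $b_i\in\F[[x]]$. The commutator of $\nabla$ with this operator is $\sum(\nabla b_i)\partial_x^i$. It kills $L_s$ and has order less than $N_s$, so it is zero. Thus $b_i\in\tau(\F)$.
\end{proof}

We call $(e_i)$ the \emph{normalized basis}. Its coefficients are universal polynomials in the $a_i$ and their derivatives. The same polynomials give the Taylor coefficients of the normalized fundamental system of any analytic linear equation of order $N_s$.

Next we explain how to substitute a polynomial for $f$ in an element of $\F$. For a large integer $b$ and a series $g$ that agrees with $f$ to high order, let
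$$
p_i:=(f^{(i)})^{[b+1]},\qquad Y_i(g):=z^{-b}(g^{(i)}-p_i)\in z\,\C[[z]],\qquad 0\le i<\ell .
$$

\begin{lemma}\label{lem:subst}
Given finitely many $a\in\F$, for all large $b$ each of them can be written uniquely as $\widehat a(z,Y(f))$, where $\widehat a(z,Y)$ is algebraic and $z^C\widehat a$ is a holomorphic germ at the origin. The correspondence $a\mapsto\widehat a$ preserves polynomial relations over $\C(z)$ and turns $\partial_i$ into $z^{-b}\partial/\partial Y_i$.
\end{lemma}

\begin{proof}
We may assume that $a\in\C[[z]]$. Take a polynomial $\Phi$ with $\Phi(z,y,a)=0$ and $e:=\ord\Phi_a(z,y,a)<\infty$. Let $b\ge2e+2$, and substitute $p_i+z^bY_i$ for $y_i$ and $a^{[e+2]}+z^{e+1}V$ for $a$. After division by $z^{2e+1}$ the equation reads $cV+z\Phi_1(z,Y,V)=0$, with a constant $c\ne0$ and a polynomial $\Phi_1$. The implicit function theorem gives $\widehat a$.

A nonzero algebraic germ cannot vanish at $Y(f)$. Otherwise the constant term of its minimal equation would be an algebraic relation among $z$ and the $y_i$. This proves uniqueness and the preservation of relations. The last assertion follows by differentiating $\Phi=0$.
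\end{proof}

For $g=f^{[m]}$ with $m$ large, put $a\ev g:=\widehat a(z,Y(g))$. This is a \emph{convergent} Laurent series. We use the same notation for operators and for finitely many coefficients of a series in $x$. By Taylor's formula, for each fixed $T\ge0$,
\begin{equation}\label{taylor}
a\equiv\sum_{|\alpha|\le T}\frac{(\partial^\alpha a)\ev g}{\alpha!}\prod_i\bigl(f^{(i)}-g^{(i)}\bigr)^{\alpha_i}\pmod{z^{(T+1)m-C}},
\end{equation}
with $C$ independent of $m$.

\section{Stokes, Liouville and Green, or the divergent solutions}\label{sec:div}

In this section $f$ is divergent, $\ell$ is arbitrary, and Assumption~\ref{ass} is in force.

\subsection{The natural scale}

A series $F=\sum F_jz^j$ is \emph{Gevrey of order} $1/k$ if $|F_j|\le C(Cj^{1/k})^j$. A function $\phi$ has $F$ as its Gevrey expansion of order $1/k$ in a sector if, on closed subsectors,
\begin{equation}\label{gevrey}
|\phi(z)-F^{[m]}(z)|\le C\bigl(Cm^{1/k}|z|\bigr)^m,\qquad m\ge1 .
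\end{equation}
If the sector has bisector $\theta$ and opening greater than $\pi/k$, then $F$ is \emph{$k$-summable in the direction} $\theta$, with sum $F^\theta=\phi$. We need four known facts; \cite{Bal,Lod} are general references for the first three.

\begin{enumerate}
\item[(S1)] (Braaksma's multisummability theorem \cite{Bra}, with Balser's decomposition.) After replacing $z$ by a suitable power of $z$, there are $k_1<\dots<k_q$ and finitely many \emph{singular} directions with the following property. For any other direction $\theta$, the series $f$ is a sum of $q$ series, depending on $\theta$, of which the $i$-th is $k_i$-summable in the direction $\theta$. Their sums add up to a solution $f^\theta$ of the differential equation. The $f^\theta$ continue one another analytically as $\theta$ moves between consecutive singular directions.

\item[(S2)] (Ramis--Sibuya.) Let bounded holomorphic functions be given on sectors that cover a punctured disc, with differences $O(\exp(-c|z|^{-k}))$, $c>0$, on the overlaps. Then they have a common asymptotic series, which is Gevrey of order $1/k$.

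\item[(S3)] A series that is $k_1$-summable in a direction and is Gevrey of order $1/k$, where $k>k_1$, is $k$-summable in that direction, with the same sum.

\item[(S4)] (Hukuhara--Turrittin, \cite[Theorem 19.1]{Was}.) Let the matrix $\mathsf A(z)$ have an asymptotic power series in a sector. In every sufficiently narrow subsector, the system $z^hY'=\mathsf AY$ has a fundamental matrix $\mathsf H(z)\operatorname{diag}(e^{q_i(z)})$. Here $\mathsf H^{\pm1}=O(|z|^{-C})$, and the $q_i$ are polynomials in a root of $1/z$, of growth $O(|z|^{-h})$.
\end{enumerate}

Braaksma's theorem concerns analytic systems $z^hY'=G(z,Y)$. The vector $Y(f)$ solves such a system by Lemma~\ref{lem:subst}, applied to $f^{(\ell)}$. The substitution in (S1) multiplies degrees and orders by the same integer, so we suppose it has been made.

Let $\Delta$ be the jump of $f^\theta$ across a singular direction. It is holomorphic in a sector about that direction and has asymptotic series zero. Subtracting two copies of \eqref{ade}, we get a homogeneous linear equation for $\Delta$, whose coefficients are asymptotic to the values of $\partial A/\partial y_i$ on $f$. By (S4), if $\Delta\not\equiv0$, then in some narrow sector $\Sigma$, for small $|z|$,
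\begin{equation}\label{jump}
-C|z|^{-k}\le\log\max_{j<\ell}|\Delta^{(j)}(z)|\le-C^{-1}|z|^{-k}.
\end{equation}
The number $k>0$ is bounded independently of $\Sigma$, and we take $\Sigma$ sufficiently close to the singular direction.

Some jump is nonzero, because $f$ diverges. From now on $k$ is the least of the exponents in \eqref{jump}, and $\Delta$, $\Sigma$ refer to a jump for which it is attained. By (S2), with the narrow sectors as overlaps, $f$ is Gevrey of order $1/k$.

Write $\Delta=f^{\theta_+}-f^{\theta_-}$ with $\theta_\pm$ close to $\Sigma$. For $\theta=\theta_\pm$ we have a decomposition
\begin{equation}\label{FG}
f=F+G,\qquad f^\theta=F^\theta+G^\theta,
\end{equation}
where $F$ is $k$-summable in the direction $\theta$, and $G^\theta$ has the Gevrey expansion $G$ of some order $1/k'<1/k$ in $\Sigma$. Indeed, if $k_1<k$ in (S1), the first summand is Gevrey of order $1/\min(k,k_2)$, being the difference of $f$ and the others. By (S3) its level can be raised to $\min(k,k_2)$. We repeat this until no level below $k$ remains.

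\subsection{The remainder at this scale}

Put
$$
z=\rho\zeta,\qquad \rho:=n^{-1/k},
$$
and normalize $P,Q$ by $\max_{|\zeta|\le1}\max(|P|,|Q|)=1$. For $B>0$ let
$$
g_B:=f^{[\lceil Bn\rceil]},\qquad r_B:=c\,B^{-1/k}.
$$
Here $c\le1$ is fixed so that $2^{1/k}C_0c\le1/4$, where $C_0$ is a Gevrey constant for $f$ and for the two functions $F^\theta$ in \eqref{FG}, on closed sectors of opening greater than $\pi/k$.

On $|\zeta|\le2r_B$ we have $C_0j^{1/k}|z|\le1/2$ for $j\le\lceil Bn\rceil$ and large $n$. Hence, for every fixed $H$,
\begin{equation}\label{trunc}
g_B-f^{[H]}=O(|z|^H)\quad\text{uniformly in $n$, for } |\zeta|\le2r_B .
\end{equation}
So shorter sections of $f$ stay bounded on larger discs.

Call a sequence of functions $\phi$ \emph{moderate} on $|\zeta|\le r$ if, for some $C$, the functions $\zeta^C\phi$ are holomorphic and $O(n^C)$ there. By \eqref{trunc}, $Y(g_B)\to0$ uniformly on $|\zeta|\le r_B$, so every $a\ev{g_B}$ is moderate on this disc. For moderate $\phi$ and fixed $\zeta$ with $0<|\zeta|<r$, the Schwarz lemma gives
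\begin{equation}\label{schwarz}
\ord\phi\ge Nn-C\quad\Longrightarrow\quad|\phi|\le n^{C'}(|\zeta|/r)^{Nn}.
\end{equation}

Let $u_Q$ be the limit of $n^{-1}\log|Q|$ in the $\zeta$-plane. For integers $B\ge d$, let $u_B$ be the limit of $n^{-1}\log|Qg_B-P|$ in $|\zeta|<r_B$.

\begin{lemma}\label{lem:finite}
We have $u_Q\not\equiv-\infty$. For some integer $B\ge d$, we have $u_B\not\equiv-\infty$, and the Riesz mass of $u_B$ at the origin lies in $[d,B)$.
\end{lemma}

\begin{proof}
The polynomial $Qg_B-P$ is bounded on $|\zeta|\le r_B$ and has order at least $dn$. So it is $O((|\zeta|/r_B)^{dn})$, which gives the lower bound for the mass. On a circle $|\zeta|=t<1$ the maximum of $\max(|P|,|Q|)$ is at least $t^n$. Since $|P|\le C|Q|+|Qg_B-P|$, a small $t$ shows that $u_Q\not\equiv-\infty$.

Suppose that no $B$ works. As $u_B\le0$, we then have $u_B\le B\log(|\zeta|/r_B)$ for all integers $B\ge d$. For $\theta=\theta_\pm$, with the notation \eqref{FG} and $m=\lceil n\log n\rceil$, let $u$ be the limit of
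$$
n^{-1}\log\bigl|Q\,(F^\theta+G^{[m]})-P\bigr| .
$$
It is defined in an infinite sector of opening greater than $\pi/k$ that contains $\Sigma$. Since $m^{1/k'}\rho\to0$, the difference $G^{[m]}-G^{[\lceil Bn\rceil]}$ is smaller than every exponential $e^{-Cn}$, locally uniformly in $\zeta$. So is $G^\theta-G^{[m]}$ in $\Sigma$.

Together with \eqref{gevrey} for $F$, this gives $u\le B\log(|\zeta|/r_B)$ for $|\zeta|<r_B$ and all $B\ge d$. Choosing $B=\lfloor(c/(e|\zeta|))^k\rfloor$, we find $u\le-C^{-1}|\zeta|^{-k}$ near the vertex. By the Phragm\'en--Lindel\"of principle, $u\equiv-\infty$.

Thus $n^{-1}\log|Qf^\theta-P|\to-\infty$ in $\Sigma$ for both directions. Subtracting, and using $u_Q\not\equiv-\infty$, we get $n^{-1}\log|\Delta(\rho\zeta)|\to-\infty$ locally uniformly in $\Sigma$. By Cauchy's estimates the same holds for the derivatives of $\Delta$. This contradicts \eqref{jump}.
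\end{proof}

We fix such a $B$ and write
$$
g=g_B,\qquad R=Qg-P,\qquad u_R=u_B,\qquad \omega=2\partial_\zeta(u_R-u_Q).
$$
The function $\omega$ is the limiting frequency of the error $R/Q$. We must keep it away from the frequencies of the operators $\LL_s$. Let $S_t=\{t<|\zeta|<2t,\ \operatorname{Re}\zeta>0\}$.

\begin{lemma}\label{lem:nonres}
There is $t<r_B/2$ such that, for every finite set $Z\subset\C$, the conditions
\begin{equation}\label{good}
\min(u_Q,u_R)(\zeta)>1+B\log(|\zeta|/r_B),\qquad \zeta^{k+1}\omega(\zeta)\notin Z
\end{equation}
hold on a subset of $S_t$ of positive area.
\end{lemma}

\begin{proof}
If $u$ is subharmonic, then $u(t\zeta)/\log t$ tends in $L^1(S_1)$, as $t\to0$, to the Riesz mass of $u$ at the origin. This mass is at most $1$ for $u_Q$ and less than $B$ for $u_R$. So the first condition fails on a proportion $o(1)$ of $S_t$.

Let $\kappa\ge d-1>0$ be the difference of the two masses. Split the rest of the Riesz charge of $u_R-u_Q$ into its parts inside and outside the circle of radius $4t$. This gives
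$$
t\,\omega(t\zeta)=\frac\kappa\zeta+\int\frac{d\sigma_t(a)}{\zeta-a}+h_t(\zeta),
$$
where the total variation $\|\sigma_t\|$ tends to $0$, and $h_t$ is holomorphic and tends to $0$ in $|\zeta|<3$.

The difference quotient of the integral, with step $h$, has the kernel $-1/((\zeta-a)(\zeta+h-a))$. This differs from $-(\zeta-a)^{-2}$, truncated to $|\zeta-a|>2|h|$, by a kernel whose $L^1$ norm does not depend on $h$. By the weak type estimate of Calder\'on and Zygmund \cite[Ch.~II]{Stein}, the quotient exceeds $\lambda$ in modulus on an area at most $C\|\sigma_t\|/\lambda$, uniformly in $h$. The integral itself is $O(\|\sigma_t\|)$ in $L^1(S_1)$.

Put $X_t(\zeta)=\zeta^{k+1}t\,\omega(t\zeta)$. The difference quotients of its main term $\kappa\zeta^k$ are bounded away from zero for small $h$. Hence the set of $\zeta\in S_1$ with $X_t(\zeta+h)=X_t(\zeta)$ has area $o(1)$ as $t\to0$, uniformly for small $h\ne0$. On the other hand, suppose that $X_t$ takes finitely many values on a set $V$. By continuity of translations in $L^1$, this equality holds on a part of $V$ whose area tends to that of $V$ as $h\to0$. So the second condition in \eqref{good} also fails on a proportion $o(1)$ of $S_t$, uniformly in $Z$.
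\end{proof}

\subsection{A Liouville--Green estimate for Wronskians}

For monic linear differential operators $\MM,\NN$ with fundamental systems $\phi=(\phi_i)$ and $\psi=(\psi_j)$, let
$$
\Res(\MM,\NN):=\frac{W(\phi,\psi)}{W(\phi)\,W(\psi)},
$$
where $W$ denotes the Wronskian. Taking the systems normalized at a point, we see that this is a universal polynomial in the coefficients of $\MM,\NN$ and their derivatives.

Put $\Omega=n/\rho=\rho^{-k-1}$, and consider sequences of germs at points $z_n$. We call $\nu$ \emph{negligible} if $\nu^{(j)}=o(\Omega^{j+1})$ at $z_n$ for all $j\ge0$. We call $\gamma$ \emph{large} if, at $z_n$,
$$
|\gamma|\ge\Omega/C,\qquad \gamma^{(j)}=o(\Omega^j|\gamma|)\quad(j\ge1).
$$
If $\gamma$ is large and $\nu$ is negligible, then $\gamma+\nu$ is large and $\gamma'/\gamma$ is negligible.

\begin{lemma}\label{lem:res}
Let $\MM=(D-\alpha_p)\cdots(D-\alpha_1)$ and $\NN=(D-\beta_q)\cdots(D-\beta_1)$, with $p,q$ fixed and all $\beta_j-\alpha_i$ large. Then $|\Res(\MM,\NN)|\ge\Omega^{pq}/C$ at $z_n$.
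\end{lemma}

\begin{proof}
For $\gamma=\beta-\alpha$ we have the identity
$$
(D-\beta-\gamma'/\gamma)(D-\alpha)=(D-\alpha-\gamma'/\gamma)(D-\beta).
$$
Starting with $\chi_1=\alpha_1$, define
$$
\gamma_j=\beta_j-\chi_j,\qquad \chi_{j+1}=\chi_j+\gamma_j'/\gamma_j,\qquad \widetilde\beta_j=\beta_j+\gamma_j'/\gamma_j .
$$
By induction the $\gamma_j$ are large and the $\widetilde\beta_j-\beta_j$ are negligible.

Choose $\psi$ so that $x_j=(D-\beta_{j-1})\cdots(D-\beta_1)\psi_j$ solves $x_j'=\beta_jx_j$. Then $W(\psi)=\prod x_j$. By the identity, the functions $\widetilde\psi_j=(D-\alpha_1)\psi_j$ satisfy
$$
(D-\widetilde\beta_{j-1})\cdots(D-\widetilde\beta_1)\widetilde\psi_j=(D-\chi_j)x_j=\gamma_jx_j .
$$
So they form a fundamental system of $\widetilde\NN=(D-\widetilde\beta_q)\cdots(D-\widetilde\beta_1)$, and $W(\widetilde\psi)=W(\psi)\prod\gamma_j$.

If $\phi_1'=\alpha_1\phi_1$, then $W(\phi_1,h_1,h_2,\dots)=\phi_1W((D-\alpha_1)h_1,(D-\alpha_1)h_2,\dots)$ for any functions $h_i$. Therefore
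$$
\Res(\MM,\NN)=\Res\bigl((D-\alpha_p)\cdots(D-\alpha_2),\widetilde\NN\bigr)\prod_j\gamma_j ,
$$
and we conclude by induction on $p$.
\end{proof}

\begin{lemma}\label{lem:point}
Let $\eta=R/Q$, and let $t$ be as in Lemma~\ref{lem:nonres}. For every $s$ there is $\zeta_0\in S_t$ such that at $z_n=\rho\zeta_0$, for large $n$,
\begin{gather}
\min(|Q|,|R|)\ge e^n(|\zeta_0|/r_B)^{Bn},\qquad |Q^{(j)}/Q|+|R^{(j)}/R|\le n^{C_j},\label{pt1}\\
\bigl|\Res\bigl(\LL_{s+1}\ev g,\ \eta\,\LL_s\ev g\,\eta^{-1}\bigr)\bigr|\ge1 .\label{pt2}
\end{gather}
\end{lemma}

\begin{proof}
Let $\zeta_i$ be the $O(n)$ zeros of $R$. For $j\ge2$,
$$
|\partial_\zeta^j\log R|\le(j-1)!\Bigl(\sum_i|\zeta-\zeta_i|^{-3/2}\Bigr)^{2j/3}.
$$
The sum has integral $O(n)$ over $S_t$, so the left-hand side is $o(n^j)$ in measure. The same is true of $Q$. Hence, along a subsequence, the following holds for almost every $\zeta_0\in S_t$. The values of $n^{-1}\log|Q|$ and $n^{-1}\log|R|$ converge to $u_Q(\zeta_0)$ and $u_R(\zeta_0)$, the second bound in \eqref{pt1} is valid, and $w=\eta'/\eta$ satisfies
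\begin{equation}\label{w}
w=\Omega\,(\omega(\zeta_0)+o(1)),\qquad w^{(j)}=o(\Omega^{j+1})\quad(j\ge1).
\end{equation}

Every monic operator over $\C((z))$ is a product of first order factors over the field of formal Puiseux series \cite[Ch.~3]{PS}. Write $\LL_{s+1}=\prod(D-\alpha_i)$ and $\LL_s=\prod(D-\beta_j)$. Let $Z$ consist of the coefficients of $z^{-k-1}$, zero or not, in the series $\alpha_i-\beta_j$. Choose $\zeta_0$ as above so that \eqref{good} holds. This gives \eqref{pt1}.

Truncate the $\alpha_i$ and $\beta_j$ at a high fixed order. Conjugation by $\eta$ replaces $\beta_j$ by $\beta_j+w$, and we claim that each $w+\beta_j-\alpha_i$ is large. If $\beta_j-\alpha_i$ has a pole of order greater than $k+1$, it dominates $w$. Otherwise $(w+\beta_j-\alpha_i)/\Omega$ has a finite limit, which is nonzero by the choice of $Z$. The bounds on the derivatives follow from \eqref{w}, since differentiating a Puiseux polynomial costs only a factor $O(1/\rho)=o(\Omega)$. By Lemma~\ref{lem:res}, the resultant of the truncated operators tends to infinity.

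Given $H$, a sufficiently high truncation makes the coefficients of these operators differ from those of $\LL_{s+1}\ev g$ and $\LL_s\ev g$ by $O(\rho^H)$ at $z_n$, together with the derivatives that occur. This follows from \eqref{trunc}. The resultant is a fixed polynomial in quantities of size $O(n^C)$, with an exponent $C$ independent of $H$. A large $H$ now gives \eqref{pt2}.
\end{proof}

\subsection{Two bounds for the minors}

The numbers $B$ and $t$ are already fixed. We choose the remaining parameters in the following order:
\begin{itemize}
\item $\delta>0$ such that $d':=(1-\delta)d/2>1$;
\item $K>1$ such that
\begin{equation}\label{K}
K^{1-d'}<(t/r_B)^B;
\end{equation}
\item $\varepsilon>0$ such that $r_\varepsilon\ge K$, and an integer $T$ such that $(T+1)\varepsilon\ge B$;
\item $s$ such that $N^*:=N_{s+2T+2}\le(1+\delta)N_s$, by Lemma~\ref{lem:L}(i).
\end{itemize}
Put $J=N_s+N_{s+1}$, so that $J-N^*\ge(1-\delta)J/2$. Take $\zeta_0$ from Lemma~\ref{lem:point}.

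We identify a series in $x$ with the column of its first $J$ coefficients. Let $M(z)$ be the matrix with the columns
$$
Q(z+x)\,e\ev{g_\varepsilon},\qquad P(z+x)\,e\ev{g_\varepsilon},
$$
where $e$ runs over a basis of $L_{s+T+1}$. It involves only the short section $g_\varepsilon$ of $f$. Let $\mathfrak m$ be the largest modulus of a $J\times J$ minor of $M$ at $z_n=\rho\zeta_0$.

\emph{Upper bound.} By Assumption~\ref{ass}, $P(z+x)\equiv Q(z+x)\xi_0$ modulo $z^{dn-C}$. Expand $\xi_0$ by \eqref{taylor} at $g_\varepsilon$; the error has order at least $Bn-C\ge dn-C$. For $|\alpha|\le T$ we have $\xi_\alpha e\in L_{s+2T+2}$, by \eqref{incl}. Thus, modulo $z^{dn-C}$, all columns of $M$ lie in the $\C((z))$-span of the $N^*$ vectors $Q(z+x)e^*\ev{g_\varepsilon}$, where $e^*$ runs over a basis of $L_{s+2T+2}$.

All entries have order at least $-C$. By multilinearity, each $J\times J$ minor therefore has order at least
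$$
(J-N^*)dn-C\ge d'Jn-C .
$$
Since $P$ and $Q$ have degree at most $n$, the entries of $K^{-n}M$ are moderate on $|\zeta|\le K$. As $|\zeta_0|<1$, \eqref{schwarz} gives
\begin{equation}\label{upper}
\mathfrak m\le n^CK^{(1-d')Jn}.
\end{equation}

\emph{Lower bound.} Let $(e_i)$ and $(\widetilde e_j)$ be the normalized bases of $L_{s+1}$ and $L_s$. Consider the $J$ formal columns
\begin{equation}\label{formal}
Q(z+x)\,e_i,\qquad Q(z+x)\,\xi_0\widetilde e_j-P(z+x)\,\widetilde e_j .
\end{equation}
Apply \eqref{taylor} at $g_\varepsilon$ to the elements $e_i$, $\widetilde e_j$ and $\xi_0\widetilde e_j$ of $L_{s+1}$. Their derivatives of order at most $T$ lie in $L_{s+T+1}$. So, modulo $z^{Bn-C}$, the matrix \eqref{formal} equals $MU$, where the entries of $U$ are fixed polynomials in the $f^{(i)}-g_\varepsilon^{(i)}$ and in functions of the form $a\ev{g_\varepsilon}$. The congruence is unaffected if we replace $f^{(i)}$ by $g^{(i)}$ in $U$. After this change $U$ is moderate on $|\zeta|\le r_B$.

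Let $\phi_i$ and $\psi_j$ be the fundamental systems of $\LL_{s+1}\ev g$ and $\LL_s\ev g$ normalized at the point $z$. Let $M^\sharp(z)$ have the columns $(Q\phi_i)(z+x)$ and $(R\psi_j)(z+x)$. It is moderate on $|\zeta|\le r_B$. By Lemma~\ref{lem:L}(ii) and \eqref{taylor} with $T=0$, it too is congruent to \eqref{formal} modulo $z^{Bn-C}$. Hence, by \eqref{schwarz},
\begin{equation}\label{close}
\|MU-M^\sharp\|\le n^C(|\zeta_0|/r_B)^{Bn}\quad\text{at } z_n .
\end{equation}

Divide the first $N_{s+1}$ columns of $M^\sharp(z_n)$ by $Q(z_n)$ and the others by $R(z_n)$. By \eqref{pt1}, the resulting matrix has entries $O(n^C)$. Up to a constant factor, its determinant is the resultant in \eqref{pt2}. Under the same division the error \eqref{close} becomes $O(n^Ce^{-n})$. Therefore $|\det MU|\ge C^{-1}|Q|^{N_{s+1}}|R|^{N_s}$ at $z_n$. The Cauchy--Binet formula and \eqref{pt1} now yield
\begin{equation}\label{lower}
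\mathfrak m\ge n^{-C}(t/r_B)^{BJn}.
\end{equation}

By \eqref{K}, the bounds \eqref{upper} and \eqref{lower} are incompatible for large $n$. So Assumption~\ref{ass} is false, and we have proved our first result.

\begin{theorem}\label{thm:div}
Let $f\in\C[[z]]$ be a divergent series that satisfies an algebraic differential equation of any order. Then $\varkappa(f)=2$.
\end{theorem}

\section{Painlev\'e and Malmquist, or the equations of the first order}\label{sec:first}

Now let $\ell=1$. By Theorem~\ref{thm:div} we may suppose that $f$ converges. Assumption~\ref{ass} is again in force.

We first recall Painlev\'e's description of the continuation of $f$. Let $S$ be a smooth projective surface with function field $\F$, on which $z$ is a morphism to $\overline\C$. The derivation $D$ defines a foliation of $S$ with finitely many singular points. Since $Dz=1$, an invariant curve contained in a fibre lies in the polar divisor of $D$, so there are finitely many such curves. Let $E\subset\overline\C$ be a finite set containing $0$, $\infty$, and the images of these curves and points.

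Over a small punctured disc, the germ $f$ defines a section of $z$. It lies in a leaf $X$ of the foliation over $\overline\C\setminus E$, and $f$ is meromorphic on $X$. Different sheets of $X$ carry different branches of $f$, because $z,f,f'$ generate $\F$. Moreover:
\begin{enumerate}
\item[(P)] Every point of $\overline\C\setminus E$ lies in a disc $U$ such that each component of the preimage of $U$ in $X$ is a finite branched covering of $U$.
\end{enumerate}
Indeed, $z$ is nonconstant on the local leaf through any point of the fibre. So that point has a flow box in which, for small $U$, the part of each plaque over $U$ is proper over $U$. Finitely many such boxes cover the fibre, and hence cover $z^{-1}(U)$ when $U$ is small.

\subsection{Multivalued solutions}

Suppose that $X$ has more than one sheet. We use the following result.

\begin{theorem}[Eremenko--Sodin \cite{ES}]\label{thm:ES}
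Let $v,u_1,\dots,u_q$, $q\ge2$, be subharmonic in a plane domain, with $\max(u_i,u_j)=v$ whenever $i\ne j$. Then $\sum u_j-(q-2)v$ agrees almost everywhere with a subharmonic function.
\end{theorem}

All the $u_j$ but the smallest equal $v$, so this function is $v+\min_ju_j$.

Normalize $P,Q$ by $\max_{|z|\le1}\max(|P|,|Q|)=1$. Let $v\le\log^+|z|$ be the limit of $n^{-1}\log\max(|P|,|Q|)$ in $\C$, and let $u$ be the limit of $n^{-1}\log|Qf-P|$ on $X$. The poles of $f$ are fixed, so they do not affect the compactness argument. For two distinct branches $f_i,f_j$, the pairs $(P,Q)$ and $(Qf_i-P,Qf_j-P)$ are related by a fixed invertible meromorphic matrix. Hence the corresponding branches of $u$ satisfy $\max(u_i,u_j)=v$. In particular $u\not\equiv-\infty$.

Define
$$
\Phi:=v+\inf_j u_j ,
$$
the infimum being over the countably many sheets. At almost every point, all $u_j$ are finite and at most one is less than $v$. So $\Phi$ is finite almost everywhere.

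Take finitely many components over a disc $U$ as in (P). By Theorem~\ref{thm:ES}, the function $v+\min u_j$ formed with their sheets is subharmonic off their finitely many critical values. It is at most $2v$, so it extends to $U$. Adding the components one at a time, we obtain $\Phi$ as a decreasing limit. Thus $\Phi$ has a subharmonic representative in $\C\setminus E$. Since $\Phi\le2v$, it extends to $\C$.

Now $\Phi\le2\log^+|z|$ everywhere, while the original branch gives $\Phi\le d\log|z|+C$ near the origin. So $\Phi-d\log|z|$ extends to a subharmonic function in $\C$ that tends to $-\infty$ at infinity. This contradicts the maximum principle.

\subsection{Single-valued solutions: the Riccati case}

Suppose now that $X$ has one sheet. Then $f$ is meromorphic in $\overline\C\setminus E$. Its set $E_0\subset E$ of essential singularities, including limits of poles, is nonempty and does not contain $0$.

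By the theorem of Malmquist \cite{Mal}, in the form proved by Eremenko \cite{Ere}, an irreducible first order equation with such a solution has no movable branch points. Let $\mathbb K$ be the field of algebraic functions of $z$. The classification of Fuchs and Poincar\'e (see \cite{Ere,Mat}) then leaves two possibilities for a transcendental $f$:
\begin{enumerate}
\item[(R)] $\F\mathbb K=\mathbb K(y)$, where $y'=a+by+cy^2$ with $a,b,c\in\mathbb K$;
\item[(W)] $f=\Psi(z,w(z))$, where $w'\in\mathbb K$, and $\Psi(z,w)$ is a rational function over $\mathbb K$ of $\wp(w),\wp'(w)$ for a fixed lattice $\Gamma$.
\end{enumerate}

Case (R) is within the scope of \cite{CC,Osg}. We recall the argument, since $f$ is only a quotient of solutions of a linear equation. If $\phi'=-cy\phi$, the pair $(\phi,y\phi)$ solves a linear system over $\mathbb K$. Hence $f=f_1/f_2$, where $f_1,f_2$ belong to the solution space $V$ of a linear equation over $\C(z)$, and $f_2'/f_2\in\F\mathbb K$ is a Puiseux series at the origin.

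Let $V_s$ be the span of the products of $s$ elements of $V$. It is the kernel of an operator over $\C(z)$, and its dimension $n_s$ grows at most polynomially. Expanding in bases normalized at the point $z$, we see that
$$
\mathcal W:=W(QV_s,PV_s)/W(V_s)^2
$$
is a determinant of size $2n_s$. Its entries are combinations of the derivatives of $P$ and $Q$ with fixed rational coefficients. So $\mathcal W$ is rational, of degree at most $2n_sn+C$. It is nonzero for large $n$: expansion in a basis over $\C(z)$ shows that a rational quotient of two elements of $V_s$ has bounded degree.

If $\psi\in f_2V_{s-1}$, then $\psi$ and $f\psi$ lie in $V_s$, so $(Qf-P)\psi\in QV_s+PV_s$. The space $f_2V_{s-1}$ is the kernel of an operator with Puiseux coefficients. Thus fixed column operations over the Puiseux field make $n_{s-1}$ columns of order at least $dn-C$. We get $n_{s-1}d\le2n_s$ for all $s$, which is incompatible with polynomial growth.

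\subsection{Single-valued solutions: the elliptic case}

In case (W) we study each point $e\in E_0$ in a coordinate in which $e=\infty$, still denoted by $z$. There $w'\sim{\rm const}\cdot z^{h-1}$. We have $h\ge0$, since otherwise $w$ and $f$ would be convergent Puiseux series.

Choose a constant $c\ne f(0)$ that is not identically a critical value of $\Psi(z,\cdot)$. The roots $c_i(z)$ of $\Psi(z,\cdot)=c$ are simple, and are given by bounded Puiseux series that are distinct modulo $\Gamma$. Replace $f$ and $\pi$ by $1/(f-c)$ and $1/(\pi-c)$, which preserves Assumption~\ref{ass}. The poles of the new $f$ near $e$ are the solutions of $w(z)-c_i(z)\in\Gamma$, and $(w-c_i)'\sim w'$. The partial fraction expansion of $1/(\Psi-c)$ in $w$ has Puiseux coefficients.

These formulas are valid in sectors of any fixed opening. They give the following properties in a small neighbourhood $U_e=\{|z|>R_0\}$.
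\begin{enumerate}
\item[(a)] Each pole $a$ is simple. Its residue, and its distance to the other poles, are at least $|a|^{-C}$ in modulus. Also $|f(z)|\le|z|^C(1+1/\operatorname{dist}(z,\text{poles}))$.
\item[(b)] Let $D(a)$ be the disc with centre $a$ and radius $|a|^{1-h}/4$. For some integer $C_1$, each doubled disc contains at most $C_1$ poles, and each point lies in at most $C_1$ discs $D(a)$.
\item[(c)] If $h>0$ and $z=n^{1/(2h)}\zeta$, the counting measure of the poles, divided by $n$, tends to $\lambda=\beta|\zeta|^{2h-2}\,d\text{Area}$, with $\beta>0$. If $h=0$, then for some $q>1$ each annulus $x\le|z|\le qx$ in $U_e$ contains at least one and at most $C$ poles.
\end{enumerate}
We take the $U_e$ disjoint and away from the interpolation point. Let $p_e$ be the number of poles of $\pi$ in $U_e$, with multiplicities. Call a pole $a$ of $f$ with $|a|>4R_0$ \emph{good} if the mean of $\log|f-\pi|$ over $D(a)$ is less than $-H\log|a|$, and \emph{bad} otherwise.

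\begin{lemma}\label{lem:match}
If the constant $H$ is large enough, there are at most $p_e$ good poles.
\end{lemma}

\begin{proof}
Choose $C_2$ so that the discs $|z-a|<|a|^{-C_2}$ are disjoint and much smaller than the $D(a)$. Suppose that $\pi$ has no pole in the small disc about $a$, and at most $2C_1$ poles in $D(a)$. Then Jensen's formula for $(z-a)(f-\pi)$, with (a) and (b), bounds the mean of $\log|f-\pi|$ over $D(a)$ below by $-H\log|a|$, for a suitable $H$.

So for each good $a$, either the small disc contains a pole of $\pi$, which we assign to $a$, or $D(a)$ contains more than $2C_1$ poles of $\pi$. In the second case at least $C_1$ of these are unassigned, and each of them lies in at most $C_1$ discs. The count follows.
\end{proof}

Consider the function
$$
m_n:=\log\frac{(|P|^2+|Q|^2)^{1/2}}{|Qf-P|}=\log\frac{(1+|\pi|^2)^{1/2}}{|f-\pi|}\ \ge\ -\log(1+|f|).
$$
Let $\mu_n$ be the Riesz measure of $\frac12\log(|P|^2+|Q|^2)$, which has mass $n$. Neither $m_n$ nor $\mu_n$ depends on the coordinate.

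\begin{lemma}\label{lem:circle}
Let $\varepsilon>0$. Along a subsequence there are circles $|z|=x_n$ in $U_e$ such that
$$
\#\{\text{poles of $f$ in $U_e$ with }|z|<x_n\}-s_e\le\mu_n(|z|>x_n)+p_e+\varepsilon n ,
$$
where $s_e$ is the derivative of the circular mean of $m_n$ with respect to $\log|z|$, at $|z|=x_n$.
\end{lemma}

\begin{proof}
If $h>0$, put $z=n^{1/(2h)}\zeta$ and work in $\zeta\ne0$. If $h=0$, let $a_n$ be a bad pole of least modulus, put $z=a_n\zeta$ and work in $|\zeta|>1/2$. By (c) and Lemma~\ref{lem:match}, $a_n$ exists and $\log|a_n|=O(n)$.

Normalize $P,Q$ on $|\zeta|\le1$ as before. Let $v$, $u_Q$ and $u_R$ be the limits of $n^{-1}$ times $\log\max(|P|,|Q|)$, $\log|Q|$ and $\log|Qf-P|$. For the last of these, the compactness principle applies after adding locally the potential of the poles. Let $\mu$ be the Riesz measure of $v$, put $m=v-u_R$, and assume that $p_e/n\to p$.

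\emph{Let $h=0$.} By (a), $u_R\le v+C$ and $v\le\max(u_Q+C,u_R)$. If $u_R\equiv-\infty$, then $u_Q\not\equiv-\infty$, so the mean of $n^{-1}\log|f-\pi|$ over $D(a_n)$ tends to $-\infty$. This is impossible for a bad pole. Hence $u_R$ is subharmonic, $m\ge-C$, and $\Delta m/2\pi\le\mu$.

\emph{Let $h>0$.} By (a), $n^{-1}\log^+|f|\to0$ in $L^1_{\rm loc}$. So $m\ge0$, and $u_Q=v$ almost everywhere on $\{m>0\}$. We claim that
\begin{equation}\label{mass}
\lambda(\{m>0\})\le p .
\end{equation}
We may assume $u_Q\not\equiv-\infty$, since otherwise $m=0$. The functions $G_n=\max(n^{-1}\log|f-\pi|,-1)$ then converge in $L^1_{\rm loc}$ to a function $G$ that is negative almost everywhere on $\{m>0\}$. For a Lipschitz function $\psi$ and a compact annulus $\mathcal A$,
$$
\frac1n\sum_{a\in\mathcal A}\psi\bigl(\text{mean of $G_n$ over $D(a)$}\bigr)\longrightarrow\int_{\mathcal A}\psi(G)\,d\lambda .
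$$
Indeed, this follows from (c) when $G_n=G$ is continuous. The general case follows by approximation in $L^1$, because the rescaled discs have area comparable to $1/n$ and bounded overlap. Take $0\le\psi\le1$ supported in $(-\infty,0)$. For large $n$ only good poles contribute to the sum, so Lemma~\ref{lem:match} gives \eqref{mass}.

Since $\lambda$ has infinite mass, \eqref{mass} excludes $u_R\equiv-\infty$. Thus $\Delta m/2\pi\le\mu+\lambda$. If the Laplacian of a function is a measure, its absolutely continuous part vanishes almost everywhere on each level set of the function \cite{APR}. As $\lambda$ is absolutely continuous, we obtain $\Delta m/2\pi\le\mu+\lambda|_{\{m>0\}}$.

In both cases the circular mean of $m$ is bounded below, so its slope has a nonnegative upper limit at infinity. Consequently the slope at $|\zeta|=r$ is at least $-\mu(|\zeta|>r)$ if $h=0$, and at least $-\mu(|\zeta|>r)-p$ if $h>0$. The circular means of $m_n/n$ are locally differences of convergent convex functions, so their slopes converge for almost every $r$. Also $\mu(|\zeta|>r)\le\liminf\mu_n(|\zeta|>r)/n$.

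If $h=0$, take such an $r$ in $(1,2)$. By (c) and Lemma~\ref{lem:match}, at most $p_e+O(1)$ poles are counted. If $h>0$, take $r$ so small that at most $\varepsilon n/2$ poles are counted.
\end{proof}

Let $\mathcal D$ be the region bounded by these circles, one for each $e\in E_0$. It contains the interpolation point, and $f$ has $O(1)$ poles outside the $U_e$. Green's formula for $m_n$ in $\mathcal D$ and Lemma~\ref{lem:circle} give
\begin{align*}
dn&\le\mu_n(\mathcal D)+\#\{\text{poles of $f$ in }\mathcal D\}-\sum_es_e\\
&\le\mu_n(\overline\C)+\sum_e(p_e+\varepsilon n)+O(1)\le(2+\varepsilon\,\#E_0)\,n+O(1).
\end{align*}
This is false for small $\varepsilon$, and so the last case is excluded.

\begin{theorem}\label{thm:first}
Let $f\in\C[[z]]\setminus\C(z)$, convergent or not, satisfy $A(z,f,f')=0$ for a nonzero polynomial $A$. Then $\varkappa(f)=2$.
\end{theorem}

\begin{remark}
The theorem holds over any field of characteristic zero. The coefficients of $A$, of $f$ and of a sequence of approximants generate a countable field, which embeds in $\C$.
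\end{remark}

\section{Wrapping up, or the Pad\'e table and what is left of Kolchin's problem}

Let $f=\sum f_jz^j$, and let $n_1<n_2<\dots$ be the normal indices of $f(1/z)$, that is, the $n$ for which the Hankel determinant $\det(f_{i+j+1})_{0\le i,j<n}$ is nonzero. The diagonal Pad\'e approximant of degree $n_j$ has order of contact $n_j+n_{j+1}$. The partial quotients of the continued fraction have degrees $n_{j+1}-n_j$. Theorems~\ref{thm:div} and~\ref{thm:first} can therefore be read as follows.

\begin{corollary}
Let $f$ be an irrational power series solution of an algebraic differential equation. If $f$ diverges, or if the equation has order one, then $n_{j+1}/n_j\to1$. Equivalently, for each $\varepsilon>0$ and all large $n$, some Hankel determinant of size between $n$ and $(1+\varepsilon)n$ is nonzero.
\end{corollary}

For example, Theorem~\ref{thm:known}(i) gives only $\varkappa\le q$ for the solution of $y=z+z^2y'+y^q$, $q\ge3$, that vanishes at the origin. The true value is $2$. Our results also apply to the divergent power series that arise in the asymptotics of the Painlev\'e transcendents, and to the Taylor series of nonconstant elliptic functions. The proofs use compactness and give no rate of convergence.

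For general nonlinear equations one cannot hope to replace $(2+o(1))n$ by $2n+O(1)$. The Rogers--Ramanujan fraction $1+z/(1+z^2/(1+\cdots))$ is a modular function up to a power of $z$, and so satisfies an algebraic differential equation. Its $j$-th convergent has degree $\lfloor(j+1)^2/4\rfloor$ and order of contact $(j+1)(j+2)/2$.

We have not settled Kolchin's problem for convergent solutions of nonlinear equations of order two or more. The argument of Section~\ref{sec:div} needs a short section of $f$ to stay bounded on a much larger disc than a long one, and this fails when the radius of convergence is finite and positive. The argument of Section~\ref{sec:first} needs property (P), which fails in the presence of a natural boundary.

\end{document}
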